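\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\ee}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Zi}{Z^{\mathrm{inst}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\begin{document}
\title{Nekrasov Partition Functions at Strong Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behaviour at infinite coupling of the Nekrasov partition function of pure four dimensional $\mathcal N=2$ gauge theory with group $SU(N)$, for every $N$ and all $\ee_1,\ee_2>0$. It has a complete asymptotic expansion in $1/\Lambda$, whose leading terms are those of the point where $N-1$ monopoles become massless. The coefficient connecting the instanton series to this expansion is a constant multiple of the inverse one-loop determinant. Hence the full partition function is independent of the Coulomb parameters up to exponentially small terms. We deduce asymptotic formulae for the volumes of instanton moduli spaces and for the norm of Gaiotto states. The proof writes the partition function as a pairing of two solutions of a heat equation on a torus.
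\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper describes the Nekrasov partition function in the limit of infinitely strong coupling. We consider pure $\mathcal N=2$ Yang--Mills theory on $\R^4$ with gauge group $SU(N)$, $N\ge2$, in the $\Omega$-background with parameters $\ee_1,\ee_2>0$. We write $\ee=\ee_1+\ee_2$. The instanton partition function \cite{Nek} depends on Coulomb parameters $a\in\C^N$ with $\sum a_j=0$, and is a sum over $N$-tuples of Young diagrams:
\begin{align*}
\Zi(a,\qq)&=\sum_{n\ge0}Z_n(a)\qq^n,\qquad
Z_n(a)=\sum_{|\vec Y|=n}\prod_{j,k=1}^N\prod_{\square\in Y_j}\frac1{w_{jk}(\square)(\ee-w_{jk}(\square))},\\
w_{jk}(\square)&=a_j-a_k-\mathrm{leg}_{Y_k}(\square)\ee_1+(\mathrm{arm}_{Y_j}(\square)+1)\ee_2 .
\end{align*}
The rational function $Z_n$ is the equivariant volume of the moduli space of framed instantons of charge $n$. The poles of its summands at positive rational $\ee_1/\ee_2$ cancel. Let
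\[
\zeta_2(s,x)=\sum_{r_1,r_2\ge0}(x+r_1\ee_1+r_2\ee_2)^{-s},\qquad \Gamma_2(x)=\exp\partial_s\zeta_2(0,x)
\]
be the double zeta and gamma functions of Barnes. The full partition function \cite{NO} includes a product over the roots $\alpha$ of $SU(N)$:
\begin{equation}\label{e-full}
Z(a,\Lambda)=\Zi(a,\Lambda^{2N})\prod_{\alpha}\frac{\Lambda^{-\zeta_2(0,\ee+\alpha(a))}}{\Gamma_2(\ee+\alpha(a))}.
\end{equation}
The exponents are given by
\begin{equation}\label{e-zeta}
\zeta_2(0,\ee+x)=\zeta_0+\frac{x(x+\ee)}{2\ee_1\ee_2},\qquad \zeta_0=\frac1{12}\Big(1+\frac{\ee^2}{\ee_1\ee_2}\Big).
\end{equation}

Formula \eqref{e-full} is an expansion at weak coupling, that is, at small $\Lambda$. The most striking predictions of Seiberg--Witten theory \cite{SW} concern the opposite regime, in which magnetic monopoles become massless. To see them in \eqref{e-full} one has to sum the series and control it as $\Lambda\to\infty$, where the dominant instanton number grows like $\Lambda^2$. We prove in Theorem \ref{t-main} that, for $\Lambda\to\infty$ with $|\arg\Lambda|<\pi/2N$,
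\begin{equation}\label{e-main}
Z(a,\Lambda)\sim C\,\Lambda^{(N-1)\zeta_0}
\exp\bigg(\frac{N^2\Lambda^2-2N\cot(\frac{\pi}{2N})\,\ee\Lambda}{\ee_1\ee_2}\bigg)
\bigg(1+\sum_{k\ge1}\frac{d_k}{\Lambda^k}\bigg).
\end{equation}
This sector is the whole $\qq$-plane cut along the negative axis. Neither $C>0$ nor the $d_k$ depend on $a$. More precisely, for some $\mu>0$,
\begin{equation}\label{e-forget}
Z(a,\Lambda)=Z(0,\Lambda)\big(1+O(e^{-\mu|\Lambda|})\big).
\end{equation}
Thus the sum over instantons builds up the double gamma functions and cancels the one-loop determinant. The $d_k$ are computed by a finite recursion. We do not evaluate the constant $C$.

The terms of \eqref{e-main} have a physical reading, which plays no role in the proof. The quadratic term is the prepotential at the point where $N-1$ monopoles are massless. The linear term is proportional to $\sum_k\sin(\pi k/N)$, the sine law of Douglas and Shenker \cite{DS}. It is the linear term of the dual prepotential \cite{DP} when all magnetic periods have size $\ee/2$. The power of $\Lambda$ is the one-loop anomaly of $N-1$ hypermultiplets with this mass.

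Earlier analytic work on these series has mostly concerned convergence. Felder and M\"uller-Lennert \cite{FML} proved that the $K$-theoretic series has a positive radius of convergence for $\ee_1,\ee_2>0$, and asked about the four dimensional limit. Four dimensional series are treated in \cite{ILT,ABT,LF} for other ranges of $\ee_1/\ee_2$. Convergence in our range comes out along the way, but is not our subject. Strong coupling has been accessible for $\ee=0$, where a Fourier transform of $Z$ is an isomonodromic tau function. For $N=2$ its connection problem was studied by Its, Lisovyy and Tykhyy \cite{ILT} and by Its and Prokhorov \cite{IP}; see \cite{BGT,GGH} for higher rank. For $N=2$ and $\ee\ne0$, strong coupling expansions were proposed by Gavrylenko, Marshakov and Stoyan \cite{GMS} on the basis of blowup equations. We know of no earlier proof that the instanton series has such an expansion when $\ee\neq0$, in any rank.

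Our starting point is the monopole formula for the Hilbert series of the moduli space \cite{CFHM,BFN,NT}. It implies that $\Zi$ is a pairing of two solutions of the non-stationary affine Toda equation. This equation entered instanton counting through the work of Braverman and Etingof \cite{BE}, and its $K$-theoretic form is a fermionic formula as in \cite{FFJMM}. For $\ee_1,\ee_2>0$ both solutions satisfy a forward heat equation on a compact torus, with a potential well that deepens with $\Lambda$. They relax to its ground state, which gives \eqref{e-main} up to a function of $a$. To find that function we follow the $K$-theoretic version of the evolution all the way to the radius of convergence. There the integral representation of \cite{FML} gives an exact product.

Section \ref{s-Z} derives the product and the heat equation. Section \ref{s-large} proves \eqref{e-main} and \eqref{e-forget}. Section \ref{s-spec} applies them to volumes of moduli spaces and to Gaiotto states, and Section \ref{s-open} lists open problems. The main estimate on propagators is proved in the Appendix.

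\section{Nekrasov Partition Functions}\label{s-Z}
The function $Z$ is invariant under a common rescaling of $\ee_1,\ee_2,a,\Lambda$. Until the end of Section \ref{s-large} we assume $\ee=1$.

\subsection{Notation}
Let $\h=\{\theta\in\R^N:\sum\theta_j=0\}$. We extend its scalar product bilinearly to $\h_\C$, write $a^2=(a,a)$, and identify $\h$ with its dual. Put $\alpha_i(\theta)=\theta_i-\theta_{i+1}$ for $i\in\Z/N$, so that $\sum\alpha_i=0$. Let $Q$ be the root lattice, $P$ its dual, and $\rho$ the Weyl vector, with $\rho^2=N(N^2-1)/12$. Let $D$ be the Voronoi cell of the origin for the lattice $2\pi P$. The symbol $\|\cdot\|$ denotes the norm of $L^2(D)$, or the operator norm.

For $\beta=(\beta_i)\in\Z_{\ge0}^{\Z/N}$ we set $\bar\beta=\sum\beta_i\alpha_i$ and $|\beta|=\sum\beta_i$. Then
\begin{equation}\label{e-height}
|\beta|=N\beta_0+(\rho,\bar\beta).
\end{equation}
We have $\bar\beta=0$ exactly when $\beta$ is a multiple of $\mathbf 1=(1,\dots,1)$. We call $a$ \emph{small} if $a\in\h$ and $|a|\le1/4$.

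\subsection{The K-theoretic Partition Function}
For $\lambda>0$ put $q=e^{-\lambda}$ and $q_i=q^{\ee_i}$. The Uhlenbeck space is the affine quotient by $GL_n$ of the variety of ADHM data $[B_1,B_2]+IJ=0$ of rank $N$. Let $H_n(a)$ be the character of its coordinate ring, in the variables $q_1,q_2,q^{a_1},\dots,q^{a_N}$. This is the $n$-th coefficient of the $K$-theoretic partition function, and
\begin{equation}\label{e-limit}
Z_n(a)=\lim_{\lambda\to0}\lambda^{2Nn}H_n(a),
\end{equation}
see \cite[Section 1]{NY}.

\begin{lem}\label{l-entire}
The function $Z_n(a)/\prod_\alpha\Gamma_2(1+\alpha(a))$ is entire.
\end{lem}
\begin{proof}
The coordinate ring is generated by the traces $\tr w$ and the entries of $JwI$, where $w$ runs over words in $B_1,B_2$ \cite{LP}. The ADHM equation lets us reorder a word modulo products of generators built from shorter words. So finitely many ordered words $B_1^{r_1}B_2^{r_2}$ suffice. Hence $H_n$ is a Laurent polynomial divided by $\prod(1-q^x)$, where $x$ runs over the weights of these generators. The weights which depend on $a$ are $\alpha(a)+r_1\ee_1+r_2\ee_2$ with $r_1,r_2\ge1$, one for each triple $(\alpha,r_1,r_2)$. The others are positive. By \eqref{e-limit}, $Z_n$ is a polynomial divided by $\prod x$. The factors depending on $a$ are cancelled by the zeros of $1/\Gamma_2$.
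\end{proof}

\begin{lem}\label{l-stable}
As $n\to\infty$, the power series $H_n$ in $q_1,q_2$ converges coefficientwise to
\[
H_\infty(a)=\prod_{r\ge1}\frac1{(1-q_1^r)(1-q_2^r)}\ \prod_{j,k=1}^N\ \prod_{r_1,r_2\ge1}\frac1{1-q_1^{r_1}q_2^{r_2}q^{a_j-a_k}} .
\]
For small $a$,
\begin{equation}\label{e-barnes}
\lim_{\lambda\to0}\lambda^{Na^2/\ee_1\ee_2}\frac{H_\infty(a)}{H_\infty(0)}=\prod_\alpha\frac{\Gamma_2(1+\alpha(a))}{\Gamma_2(1)}.
\end{equation}
\end{lem}
\begin{proof}
By the Weyl integration formula, \cite[Theorem 1]{FML} says that $H_n$ is the average over $X\in U(n)$ of
\[
\exp\sum_{r\ge1}\frac1r\Big((q_1^r+q_2^r-q^r)|\tr X^r|^2+q^{r/2}\sum_j\big(q^{ra_j}\,\overline{\tr X^r}+q^{-ra_j}\tr X^r\big)\Big).
\]
Each coefficient of this series is a polynomial in the traces and their conjugates. For large $n$ its average is the same as if the $\tr X^r$ were independent complex Gaussians of variance $r$ \cite{DiS}. The Gaussian integral is
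\[
\prod_{r\ge1}\frac1{(1-q_1^r)(1-q_2^r)}\exp\frac{q^r\sum_{j,k}q^{r(a_j-a_k)}}{r(1-q_1^r)(1-q_2^r)}=H_\infty(a).
\]
For $x>0$ and $\Re s=3$ we have
\[
-\sum_{r_1,r_2\ge0}\log(1-q^{x+r_1\ee_1+r_2\ee_2})=\frac1{2\pi\ii}\int\Gamma(s)\zeta(s+1)\zeta_2(s,x)\lambda^{-s}\,ds .
\]
Move the contour to $\Re s=-1/2$. The poles at $s=1,2$ contribute an affine function of $x$, and the pole at $s=0$ contributes $\log\Gamma_2(x)-\zeta_2(0,x)\log\lambda$. Now put $x=1+\alpha(a)$ and sum over $\alpha$. Since $\sum\alpha(a)=0$ and $\sum\alpha(a)^2=2Na^2$, formula \eqref{e-zeta} gives \eqref{e-barnes}.
\end{proof}

\subsection{The Monopole Formula}
Consider the cyclic quiver with $N$ vertices, dimension $n$ at each vertex, and a one dimensional framing at the vertex $0$. Nakajima and Takayama \cite{NT} proved that its Coulomb branch is equivariantly isomorphic to the Uhlenbeck space. The character of a Coulomb branch is given by the monopole formula \cite[Section 2]{BFN}. Together these results prove the following identity, proposed in \cite{CFHM}.

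\begin{thm}[\cite{BFN,NT}]\label{t-monopole}
Let $m$ run over arrays of integers $m_{i,1}\ge\dots\ge m_{i,n}$, $i\in\Z/N$, and let $n_{i,y}$ be the number of $j$ with $m_{i,j}=y$. Then
\[
H_n(a)=\sum_m q^{d(m)+\frac12(\ee_1-\ee_2)\sum_jm_{0,j}+\sum_{i,j}\alpha_i(a)m_{i,j}}\prod_{i}\prod_{y\in\Z}\frac1{(q;q)_{n_{i,y}}},
\]
where
\[
d(m)=\frac12\sum_{i,j,k}|m_{i,j}-m_{i+1,k}|-\sum_i\sum_{j<k}|m_{i,j}-m_{i,k}|+\frac12\sum_j|m_{0,j}| .
\]
\end{thm}
The dictionary between the torus variables can be read off from the functions $\tr B_1$, $\tr B_2$ and $JI$, which have weights $q_1$, $q_2$ and $q^{1+a_j-a_k}$.

We separate the positive and negative entries of $m$. For $\kappa>0$ put
\[
E_\beta=\tfrac12\bar\beta^2+\kappa\beta_0+(a,\bar\beta).
\]
A superscript $+$ will mean that an object is evaluated at $(a,\kappa)=(a,\ee_1)$, and a superscript $-$ that it is evaluated at $(-a,\ee_2)$. For $y\ge1$, let $\beta_i^{y}$ count the $j$ with $m_{i,j}\ge y$, and let $\beta_i^{-y}$ count those with $m_{i,j}\le-y$. Write each absolute value in $d(m)$ as a sum over the unit intervals that it spans. An interval with counting vector $\beta$ contributes
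\[
\frac12\sum_i\big(\beta_i(n-\beta_{i+1})+\beta_{i+1}(n-\beta_i)\big)-\sum_i\beta_i(n-\beta_i)+\frac{\beta_0}2=\frac{\bar\beta^2+\beta_0}2 .
\]
So the exponent of $q$ in Theorem \ref{t-monopole} is $\sum_{y\ge1}(E^+_{\beta^y}+E^-_{\beta^{-y}})$. With $(q)_\beta=\prod_i(q;q)_{\beta_i}$ we obtain
\begin{equation}\label{e-fermionic}
H_n=\sum_{\beta+\beta'\le n\mathbf 1}\frac{f^+_\beta f^-_{\beta'}}{(q)_{n\mathbf 1-\beta-\beta'}},\qquad
f_\beta=q^{E_\beta}\sum_{\gamma\le\beta}\frac{f_\gamma}{(q)_{\beta-\gamma}},\qquad f_0=1 .
\end{equation}
We introduce the generating functions
\[
F_\lambda(z,\theta)=\sum_\beta f_\beta z^{|\beta|}e^{\ii(\bar\beta,\theta)},\qquad
M(z,\theta)=\sum_\beta\frac{z^{|\beta|}e^{\ii(\bar\beta,\theta)}}{(q)_\beta}=\prod_i\frac1{(ze^{\ii\alpha_i(\theta)};q)_\infty}.
\]
Let $a$ be small. Then $E_\beta\ge\frac14\bar\beta^2+\kappa\beta_0\ge c|\beta|$ for some $c>0$, by \eqref{e-height}. Iterating \eqref{e-fermionic}, we see that the coefficients of $F_\lambda(z,0)$ are positive and bounded by those of $\prod_{k\ge1}M(q^{ck}z,0)$. Therefore $F_\lambda$ converges at $z=1$, and
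\begin{equation}\label{e-majorant}
F_\lambda(z,0)\le\exp(\mathrm{const}\cdot z/\lambda^2)\qquad(0\le z\le\tfrac12,\ \lambda\le1).
\end{equation}
By \eqref{e-fermionic}, the coefficients of the series $H_n$ are nonnegative and increase with $n$. Monotone convergence and Lemma \ref{l-stable} give
\begin{equation}\label{e-endpoint}
F^+_\lambda(1,0)F^-_\lambda(1,0)=(q;q)_\infty^N\,H_\infty(a).
\end{equation}

\subsection{A Heat Equation}
Let $\delta_i$ be the $i$-th unit vector. By induction from \eqref{e-fermionic}, $\lambda^{2|\beta|}f_\beta$ tends as $\lambda\to0$ to the solution of
\begin{equation}\label{e-toda}
E_\beta J_\beta=\sum_{i:\,\beta_i>0}J_{\beta-\delta_i},\qquad J_0=1 .
\end{equation}
Only the terms with $\beta+\beta'=n\mathbf 1$ survive in the limit \eqref{e-limit}. Hence
\begin{equation}\label{e-Zn}
Z_n=\sum_{\beta+\beta'=n\mathbf 1}J^+_\beta J^-_{\beta'} .
\end{equation}
This is an identity of rational functions of $a$. For $N=2$ and $n=1$, for instance, the four terms add up to $2/\ee_1\ee_2(1-(a_1-a_2)^2)$.

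For $a$ in a compact subset of $\h_\C$ we have $\Re E_\beta\ge c|\beta|$ for all but finitely many $\beta$. So the hyperplanes $E^\pm_\beta=0$, $\beta\ne0$, form a locally finite family. We call $a$ \emph{regular} if it lies on none of them. Small $a$ are regular. Locally uniformly in regular $a$, \eqref{e-toda} gives $|J_\beta|\le\mathrm{const}^{|\beta|}/|\beta|!$. Thus
\[
F(\Lambda^2,\theta)=\sum_\beta J_\beta\Lambda^{2|\beta|}e^{\ii(\bar\beta,\theta)}
\]
is entire in $\Lambda^2$ and $\theta$. We put
\[
p=a-\frac{\kappa\rho}N,\qquad \Lambda=\Lambda(t)=e^{\ii\varphi+\kappa t/2N},\qquad V(\theta)=\sum_ie^{\ii\alpha_i(\theta)},
\]
where $\varphi$ is a fixed angle, and define
\[
\Psi_a(t,\theta)=\Lambda^{-Np^2/\kappa}e^{\ii(p,\theta)}F(\Lambda^2,\theta).
\]

\begin{thm}\label{t-heat}
For regular $a$ the function $\Psi_a$ satisfies
\begin{equation}\label{e-heat}
\partial_t\Psi=\tfrac12\nabla^2\Psi+\Lambda^2V\Psi .
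\end{equation}
With $\Psi^+$ and $\Psi^-$ evaluated at the same value of $\Lambda$,
\begin{equation}\label{e-pairing}
\Lambda^{-Na^2/\ee_1\ee_2}\Zi(a,\Lambda^{2N})=\frac{\Lambda^{(N^2-1)/12}}{|D|}\int_D\Psi^+\Psi^-e^{\ii(\rho,\theta)/N}\,d\theta .
\end{equation}
The function $Z$ is entire in $a$ and $\log\Lambda$.
\end{thm}
\begin{proof}
By \eqref{e-height},
\begin{equation}\label{e-square}
E_\beta=\tfrac12(\bar\beta+p)^2-\tfrac12p^2+\kappa|\beta|/N .
\end{equation}
So \eqref{e-heat} is a restatement of \eqref{e-toda}. Formula \eqref{e-pairing} follows from \eqref{e-Zn}, because
\[
p^++p^-=-\frac\rho N,\qquad \frac{(p^+)^2}{\ee_1}+\frac{(p^-)^2}{\ee_2}=\frac{a^2}{\ee_1\ee_2}+\frac{\rho^2}{N^2}.
\]
The series for $Z$ therefore converges locally uniformly at regular $a$. Its terms are entire by Lemma \ref{l-entire}. Every $a$ is the centre of a complex disc whose boundary consists of regular points, so the maximum principle gives locally uniform convergence everywhere.
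\end{proof}

There is a discrete version of \eqref{e-heat} for $\lambda>0$, small $a$ and $\varphi=0$. Put $z=\lambda^2\Lambda(t)^2$ and define $\Psi_{a,\lambda}$ like $\Psi_a$, with $F_\lambda(z,\theta)$ in place of $F$. Write $M_t=M(z,\cdot)$. By \eqref{e-fermionic} and \eqref{e-square},
\[
\Psi_{a,\lambda}(t+\lambda)=e^{\lambda\nabla^2/2}M_t\Psi_{a,\lambda}(t).
\]
It is convenient to stop in the middle of a step. The functions $\hat\Psi_{a,\lambda}(t+\frac\lambda2)=e^{\lambda\nabla^2/4}M_t\Psi_{a,\lambda}(t)$ satisfy
\begin{equation}\label{e-discrete}
\hat\Psi(t+\tfrac\lambda2)=e^{\lambda\nabla^2/4}M_t\,e^{\lambda\nabla^2/4}\,\hat\Psi(t-\tfrac\lambda2).
\end{equation}
Let $t_\lambda$ be the time at which $z=1$. We use \eqref{e-discrete} on the grid $t_\lambda-\frac\lambda2-\lambda\Z_{\ge0}$. By \eqref{e-majorant} and coefficientwise convergence,
\begin{equation}\label{e-converge}
\hat\Psi_{a,\lambda}(t)\to\Psi_a(t)\quad\text{in }L^2(D)\text{ as }\lambda\to0,
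\end{equation}
locally uniformly in $t$.

\section{The Strong Coupling Limit}\label{s-large}
We fix $\kappa>0$ and a closed interval of angles inside $|\varphi|<\pi/2N$. The case $\lambda=0$ refers to \eqref{e-heat} and the case $\lambda>0$ to \eqref{e-discrete}. All estimates are uniform in $\varphi$, in $\lambda$, and in $p$ in compact sets.

\subsection{Propagators}
The equations do not contain $a$. It enters through the initial data and the boundary condition
\[
u(\theta+2\pi w)=e^{2\pi\ii(p,w)}u(\theta),\qquad w\in P .
\]
We identify the space of such functions with $L^2(D)$ by restriction. The evolution from time $t$ to time $t'$ is then an operator $T_p$ on $L^2(D)$.

Given $L\ge1$, we call $[t,t']$ a \emph{block} if $L\le|\Lambda(t)|(t'-t)\le3L$. For $\lambda>0$ we require its ends to lie on the grid. Since a step has length $\lambda\le1/\Lambda$, any late interval of time that is at least as long as a block can be cut into blocks. Across a block, $|\Lambda|$ increases by an amount between two positive constants depending on $L$.

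A \emph{Gaussian at time $t$} is a function
\[
v(\theta)=|\Lambda(t)|^{(N-1)/4}\exp\big(-\tfrac12|\Lambda(t)|(\theta,G\theta)\big),\qquad G\in\mathcal G .
\]
Here $\mathcal G$ is a compact set of complex symmetric matrices with positive definite real part. We write $v\otimes v$ for the operator $u\mapsto v\int_Dvu$.

\begin{prop}\label{p-block}
The set $\mathcal G$ can be chosen so that the following holds. For every $\delta>0$ there are $L,\mu,C_1>0$ such that, for every block with $|\Lambda|=|\Lambda(t)|$ large enough, there are a number $s\ne0$ and a Gaussian $v$ at time $t$ with
\[
\|s^{-1}T_0-v\otimes v\|\le\delta,\qquad\|T_p-T_0\|\le e^{-\mu|\Lambda|}|s| .
\]
If $\lambda=0$, then $\|T_0\|\le\exp\int_t^{t'}N\Re\Lambda^2\le|\Lambda|^{C_1}|s|$, and the first of these inequalities holds on any interval.
\end{prop}
The proof is postponed to Appendix \ref{s-app}. We are free to enlarge $\mathcal G$, so we may assume that it contains the matrices of the finitely many other families of Gaussians met below.

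Products of operators close to rank one are controlled by a cone argument, a simple form of the avalanche principle \cite{GS}.

\begin{lem}\label{l-cone}
For each $K\ge1$ there are $\delta,C_2>0$ with the following property. Let $A_j$, $v_j$, $w_j$ be finite or infinite sequences of operators, vectors and linear forms on a Hilbert space, with
\[
\|v_j\|,\|w_j\|\le K,\qquad|w_{j+1}(v_j)|\ge1/K,\qquad\|A_j-v_jw_j\|\le\delta .
\]
Let $0\le\eta_j\le\delta$ and $\sum\eta_j\le1$. Call a sequence $(u_j)$ an orbit if $\|u_{j+1}-A_ju_j\|\le\eta_j\|u_j\|$ for all $j$. Suppose that an orbit $(e_j)$ satisfies
\begin{equation}\label{e-cone}
0<\|e_j\|\le2K^2|w_j(e_j)|
\end{equation}
for $j=0$. Then \eqref{e-cone} holds for all $j$. For another orbit, write $u_j=x_je_j+r_j$ with $w_j(r_j)=0$, and put $\phi_j=\|r_j\|/\|e_j\|$ and $m=|x_0|+\phi_0$. Then $|x_j|+\phi_j\le C_2m$ and
\[
\phi_j\le2^{-j}\phi_0+C_2m\sum_{i<j}2^{i-j}\eta_i,\qquad
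\sum_{i\ge j}|x_{i+1}-x_i|\le\phi_j+C_2m\sum_{i\ge j}\eta_i .
\]
\end{lem}
\begin{proof}
If \eqref{e-cone} holds for $j$, then $e_{j+1}=w_j(e_j)(v_j+r)$ with $\|r\|\le4K^2\delta$. For small $\delta$ this gives \eqref{e-cone} for $j+1$, and also $\|e_{j+1}\|\ge\|e_j\|/4K^4$. Since $\|A_jr_j\|\le\delta\|r_j\|$, we have
\[
\|u_{j+1}-x_je_{j+1}\|\le2\delta\|r_j\|+2\eta_j|x_j|\,\|e_j\| .
\]
By \eqref{e-cone}, the projections on $\C e_{j+1}$ and $\ker w_{j+1}$ are bounded in terms of $K$. Hence, for small $\delta$,
\[
|x_{j+1}-x_j|+\phi_{j+1}\le\tfrac12\phi_j+\mathrm{const}\cdot\eta_j|x_j| .
\]
In particular $|x_j|+\phi_j$ grows by a factor at most $1+\mathrm{const}\cdot\eta_j$ in each step. The other two claims follow by iterating and by summing this inequality.
\end{proof}

We apply the lemma to consecutive blocks $[t_j,t_{j+1}]$, with $A_j=s_j^{-1}T_0$ and $w_j=\int_Dv_j\,\cdot$. Gaussian integrals do not vanish and $\mathcal G$ is compact. So there is $K$, independent of $L$, such that Gaussians at the same or at consecutive late times satisfy $\|v\|\le K$ and $|\int_Dvv'|\ge1/K$. We choose this $K$, then $\delta$ by Lemma \ref{l-cone}, and then $L$ by Proposition \ref{p-block}. Two facts will be used repeatedly.
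\begin{itemize}
\item A function close to a nonzero multiple of a Gaussian, in relative norm, satisfies \eqref{e-cone}.
\item After division by $s_0\cdots s_{j-1}$, a solution with any boundary condition $p$ is an orbit with $\eta_j=e^{-\mu|\Lambda(t_j)|}$, provided that $t_0$ is large.
\end{itemize}

\subsection{The Formal Solution}
The matrix $(\alpha_i,\alpha_j)$ is circulant. It follows that the quadratic form $\sum_i\alpha_i(y)^2$ on $\h$ has eigenvalues $\omega_k^2$, where
\[
\omega_k=2\sin\frac{\pi k}N\quad(1\le k<N),\qquad\sigma:=\sum_k\omega_k=2\cot\frac\pi{2N}.
\]
Let $\Omega$ be its positive square root. The operator $\mathcal L=\frac12\nabla_y^2-\frac12\sum\alpha_i(y)^2+\frac\sigma2$ is a harmonic oscillator with kernel spanned by $\psi_0=e^{-(y,\Omega y)/2}$.

\begin{lem}\label{l-formal}
Equation \eqref{e-heat} has a formal solution
\[
\Phi=\exp\Big(\frac{N^2\Lambda^2-N\sigma\Lambda}\kappa\Big)\Lambda^\nu\sum_{k\ge0}\Lambda^{-k/2}\psi_k(\sqrt\Lambda\,\theta),\qquad
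\nu=\frac{N^2-1}{12\kappa}+\frac{N-1}4,
\]
where $\psi_k/\psi_0$ is a polynomial of the same parity as $k$.
\end{lem}
\begin{proof}
Put $V_r(y)=\frac{\ii^r}{r!}\sum_i\alpha_i(y)^r$. Since $\partial_t=\frac\kappa{2N}\Lambda\partial_\Lambda$ and $V_1=0$, the equation becomes
\begin{equation}\label{e-recursion}
\mathcal L\psi_k=\frac\kappa{2N}\Big(\nu-\frac{k-2}2+\frac12y\cdot\nabla\Big)\psi_{k-2}-\sum_{r\ge3}V_r\psi_{k+2-r}.
\end{equation}
It can be solved if the right hand side is orthogonal to $\psi_0$. For odd $k$ this holds by parity. For $k=2$ it determines $\nu$. For even $k>2$ it determines the multiple of $\psi_0$ left free in $\psi_{k-2}$, which enters with the nonzero coefficient $-\kappa(k-2)/4N$.

To compute $\nu$, let $\langle\cdot\rangle$ denote the expectation value in the normalized state $\psi_0$. The condition for $k=2$ reads
\[
\frac\kappa{2N}\Big(\nu-\frac{N-1}4\Big)=\langle V_4\rangle-\langle V_3\mathcal L^{-1}V_3\rangle .
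\]
The variables $\alpha_i(y)$ are Gaussian, with covariance $\frac1{2N}\sum_k\omega_ke^{2\pi\ii k(i-j)/N}$. The polynomial $V_3$ is Wick ordered because $\sum\alpha_i=0$. By Wick's theorem the right hand side equals
\[
\frac{\sigma^2}{32N}-\frac S{48N},\qquad S=\sum_{k_1+k_2+k_3\in\{N,2N\}}\frac{\omega_{k_1}\omega_{k_2}\omega_{k_3}}{\omega_{k_1}+\omega_{k_2}+\omega_{k_3}} .
\]
The substitution $k\mapsto N-k$ exchanges the two parts of $S$. If $k_1+k_2+k_3=N$, the summand is $2(\sum_l\cos(\pi k_l/N)-1)$, by the usual identities for the angles of a triangle. Fej\'er's formula gives $\sum_k(N-1-k)\cos(\pi k/N)=\frac12(1+\frac14\sigma^2-N)$. Therefore
\[
S=6\big(1+\tfrac14\sigma^2-N\big)-2(N-1)(N-2)=\tfrac32\sigma^2-2(N^2-1).
\]
The right hand side is thus $(N^2-1)/24N$, which gives $\nu$.
\end{proof}

From now on $\Phi$ denotes a truncation of this series, multiplied by a smooth function that is supported in the interior of $D$ and equals one near the origin. Given $k$, a long enough truncation solves \eqref{e-heat} up to an error of norm $O(|\Lambda|^{-k})\|\Phi\|$.

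\subsection{Asymptotics of the Solutions}
\begin{thm}\label{t-wave}
For regular $a$ there is a number $c(a)$, depending also on $\kappa$ and $\varphi$, with the following properties.
\begin{enumerate}
\item[(a)] For every $k$ and every long enough truncation,
\[
\|\Psi_a-c(a)\Phi\|=O(|\Lambda|^{-k})\|\Phi\|,
\]
uniformly in $\varphi$ and locally uniformly in $a$. The function $c$ is holomorphic in $a$.
\item[(b)] If $c(0)$ is bounded away from zero on the range of angles considered, then, with the same uniformity and for some $\mu>0$,
\[
\Big\|\Psi_a-\frac{c(a)}{c(0)}\Psi_0\Big\|=O(e^{-\mu|\Lambda|})\|\Psi_0\| .
\]
\item[(c)] If $a$ is small and $\varphi=0$, then $c(a)\ne0$ and
\[
\lim_{\lambda\to0}\frac{\Psi_{a,\lambda}(t_\lambda,0)}{\Psi_{0,\lambda}(t_\lambda,0)}=\frac{c(a)}{c(0)} .
\]
\end{enumerate}
\end{thm}
\begin{proof}
(a) Inside a block $[t,t']$, the explicit form of $\Phi$ gives $\|\Phi(r)\|\le\mathrm{const}\cdot\|\Phi(t)\|\exp\int_t^rN\Re\Lambda^2$. Duhamel's formula and the last part of Proposition \ref{p-block} then show that $\Phi$ defines an orbit, with $\eta_j$ bounded by any prescribed negative power of $|\Lambda(t_j)|$. This orbit satisfies \eqref{e-cone}. Apply Lemma \ref{l-cone} with $e$ given by $\Phi$ and $u$ by $\Psi_a$. Since $|\Lambda(t_j)|$ grows linearly in $j$, the numbers $x_j$ converge to a limit $c(a)$, and the estimate holds at the times $t_j$. Any late time can be made an endpoint by changing a bounded number of blocks. This changes neither $c(a)$ nor the constants. The limit does not depend on the truncation, and it is locally uniform in $a$, hence holomorphic.

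(b) By (a), $\Psi_0$ satisfies \eqref{e-cone} at late times. Apply Lemma \ref{l-cone} to $\Psi_0$ and $\Psi_a$. Now $\eta_j$ decays exponentially, and the limit of $x_j$ is $c(a)/c(0)$ by (a).

(c) Here $p$ is real, so the functions $e^{\ii(p+\gamma,\theta)}$, $\gamma\in Q$, form an orthogonal basis of $L^2(D)$. In this basis the evolution has nonnegative matrix elements, and all coefficients of $\Psi_a$ are strictly positive. At a late time, choose a finite combination $e$ of basis vectors that is close to a Gaussian, and let it evolve. Its coefficients are initially bounded in modulus by a multiple of those of $\Psi_a$, and they remain so. Thus $\|e\|\le\mathrm{const}\cdot\|\Psi_a\|$ at all later times. On the other hand, Lemma \ref{l-cone} with this $e$ and with $u$ given by $\Phi$ yields $\|\Phi\|\le\mathrm{const}\cdot\|e\|$ at the times $t_j$. By (a) we conclude that $c(a)\ne0$.

Let $\varepsilon>0$ and $x=c(a)/c(0)$. Choose $t_*$ so late that $\Psi_0(t_*)$ is close to a multiple of a Gaussian, that
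\[
\|\Psi_a(t_*)-x\Psi_0(t_*)\|<\varepsilon\|\Psi_0(t_*)\|,
\]
and that $\sum\eta_j<\varepsilon$ for blocks starting near $t_*$. For small $\lambda$, \eqref{e-converge} shows that the same holds for $\hat\Psi_{a,\lambda}$ and $\hat\Psi_{0,\lambda}$ at the grid point $t_0$ nearest to $t_*$. Cut $[t_0,t_\lambda-\frac\lambda2]$ into blocks, ending at $t_J$. Then
\[
\Psi_{a,\lambda}(t_\lambda,0)=(\pi\lambda)^{-(N-1)/2}\int_\h e^{-\theta^2/\lambda}\,\hat\Psi_{a,\lambda}(t_J,\theta)\,d\theta .
\]
Since $\lambda\Lambda(t_J)\to1$, the kernel is a multiple of a Gaussian at time $t_J$. We use this Gaussian to define $w_J$. The integral over the complement of $D$ is exponentially small in $1/\lambda$ relative to the norm. Apply Lemma \ref{l-cone} to $\hat\Psi_{0,\lambda}$ and $\hat\Psi_{a,\lambda}$. We have $x_0=x+O(\varepsilon)$ and $\phi_0=O(\varepsilon)$, so $x_J=x+O(\varepsilon)$, with constants independent of $\lambda$ and $\varepsilon$. The quotient in (c) is $x_J+o(1)$ as $\lambda\to0$. Since $\varepsilon$ is arbitrary, the proof is complete.
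\end{proof}

\subsection{The Connection Coefficient and Conclusion}
\begin{thm}\label{t-main}
Let $N\ge2$ and $\ee_1,\ee_2>0$. The partition function $Z(a,\Lambda)$ is entire in $a$ and $\log\Lambda$. There are $C>0$ and real numbers $d_1,d_2,\dots$, depending only on $N,\ee_1,\ee_2$, such that the asymptotic expansion \eqref{e-main} holds as $\Lambda\to\infty$. It is uniform in closed subsectors of $|\arg\Lambda|<\pi/2N$ and for $a$ in compact subsets of $\h_\C$. In each such subsector, \eqref{e-forget} holds for some $\mu>0$, with the same uniformity.
\end{thm}
\begin{proof}
The first statement is part of Theorem \ref{t-heat}. Let $a$ be regular. We insert Theorem \ref{t-wave}(a) in \eqref{e-pairing} and substitute $y=\sqrt\Lambda\,\theta$ in $\int_D\Phi^+\Phi^-e^{\ii(\rho,\theta)/N}$. Odd powers of $\Lambda^{-1/2}$ drop out by parity. The leading term is a positive multiple of
\[
\Lambda^{(N^2-1)/12\ee_1\ee_2}\exp\frac{N^2\Lambda^2-N\sigma\Lambda}{\ee_1\ee_2},
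\]
and has the same order of magnitude as $\|\Phi^+\|\,\|\Phi^-\|$. By \eqref{e-zeta}, the remaining power of $\Lambda$ in $Z$ is
\[
\frac{N^2-1}{12}\Big(1+\frac1{\ee_1\ee_2}\Big)-N(N-1)\zeta_0=(N-1)\zeta_0 .
\]
This proves \eqref{e-main}, with coefficients $d_k$ that are determined by \eqref{e-recursion} and do not depend on $a$, but with $C$ replaced by
\[
C(a,\varphi)=\mathrm{const}\cdot\frac{c^+(a)c^-(a)}{\prod_\alpha\Gamma_2(1+\alpha(a))} .
\]

We show that this is a constant. Divide $Z$ by the leading term of \eqref{e-main} without $C$, replace $\Lambda$ by $R\Lambda$, and let $R\to\infty$. We get holomorphic functions of $\Lambda$ converging locally uniformly to $C(a,\arg\Lambda)$. So $C(a,\varphi)$ does not depend on $\varphi$. Now let $\varphi=0$ and let $a$ be small. At $t=t_\lambda$ we have $\Lambda=1/\lambda$. By Theorem \ref{t-wave}(c), \eqref{e-endpoint} and \eqref{e-barnes},
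\[
\frac{c^+(a)c^-(a)}{c^+(0)c^-(0)}=\lim_{\lambda\to0}\lambda^{Na^2/\ee_1\ee_2}\frac{H_\infty(a)}{H_\infty(0)}=\prod_\alpha\frac{\Gamma_2(1+\alpha(a))}{\Gamma_2(1)} .
\]
Hence $C(a,\varphi)$ is a nonzero constant for small $a$. By analytic continuation it is constant on the connected set of regular $a$. Since $Z(0,\Lambda)>0$ for $\Lambda>0$, the constant is positive and the $d_k$ are real.

The numbers $c^\pm(0)$ are bounded uniformly in $\varphi$, and their product is a nonzero constant. So Theorem \ref{t-wave}(b) applies to both factors in \eqref{e-pairing}, and gives \eqref{e-forget}. Finally, the error terms in \eqref{e-main} and \eqref{e-forget} are entire in $a$. The estimates therefore extend from regular $a$ to all $a$ by the maximum principle, as in the proof of Theorem \ref{t-heat}.
\end{proof}

\section{Specialization: Volumes and Gaiotto States}\label{s-spec}
We drop the normalization $\ee=1$.

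\subsection{Volumes of Instanton Moduli Spaces}
Put
\[
A=\frac{N^2}{\ee_1\ee_2},\qquad B=\frac{2\ee\cot(\pi/2N)}{\sqrt{\ee_1\ee_2}},\qquad\gamma(a)=(N^2-1)\zeta_0+\frac{Na^2}{\ee_1\ee_2}.
\]
\begin{thm}\label{t-volume}
Suppose that $a$ is not a pole of $\prod_\alpha\Gamma_2(\ee+\alpha(a))$. As $n\to\infty$,
\[
Z_n(a)\sim NC\prod_\alpha\Gamma_2(\ee+\alpha(a))\;\frac{A^{Nn}}{(Nn)!}\Big(\frac{Nn}A\Big)^{\gamma(a)/2}e^{-B\sqrt{Nn}-B^2/8}.
\]
The entire function $\Zi(a,\qq)$ of $\qq$ has order $1/N$ and type $A$. Every open sector containing the negative axis contains all but finitely many of its zeros.
\end{thm}
\begin{proof}
Put $m=Nn$. Cauchy's formula on $\Lambda^2=(m/A)e^{\ii\phi}$ gives
\[
Z_n=\frac N{2\pi}\int_{-\pi/N}^{\pi/N}\Zi(a,\Lambda^{2N})\Lambda^{-2m}\,d\phi .
\]
By Lemma \ref{l-max} below, $\Re(\Lambda^2V)\le N\Re\Lambda^2$ on this arc. The $L^2$ energy estimate for \eqref{e-heat} and formula \eqref{e-pairing} give $|\Zi|\le m^{\mathrm{const}}e^{m\cos\phi}$, first for regular $a$ and then by the maximum principle. So small neighbourhoods of the endpoints are negligible. On the rest of the arc, Theorem \ref{t-main} gives
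\[
\Zi\sim C\prod_\alpha\Gamma_2(\ee+\alpha(a))\,\Lambda^{\gamma(a)}\exp\big(me^{\ii\phi}-B\sqrt m\,e^{\ii\phi/2}\big).
\]
Only $|\phi|\le m^{-2/5}$ contributes. With $\phi=x/\sqrt m$ we are left with the integral $\int e^{-x^2/2-\ii Bx/2}dx=\sqrt{2\pi}\,e^{-B^2/8}$, and Stirling's formula gives the first claim. It implies the values of the order and the type. The statement on zeros follows from \eqref{e-main}.
\end{proof}

\begin{rmk}
For $N=2$, $\ee_1=\ee_2=\frac12$ and $a=0$, formula \eqref{e-Zn} gives $Z_1=8$ and $Z_2=704/27$. Their ratio is about $3.26$. The asymptotic formula, in which $C$ cancels, already gives $3.16$.
\end{rmk}

\subsection{Norm of Gaiotto States}
Let $b>0$ and $\ee=b+b^{-1}$. Consider the Verma module of the Virasoro algebra with central charge $1+6\ee^2\ge25$ and highest weight $\ee^2/4-x^2$, outside the zeros of the Kac determinant. The Gaiotto state $G_\xi$ \cite{Gai} is the vector in its completion with leading coefficient one that satisfies $L_1G_\xi=\xi G_\xi$ and $L_2G_\xi=0$. By the AGT relation \cite{HJS}, its Shapovalov square is $\Zi((x,-x),\xi^2)$ with $\ee_1=b$, $\ee_2=b^{-1}$. Theorem \ref{t-main} yields the following.

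\begin{thm}
As $\xi\to\infty$ in a closed subsector of $|\arg\xi|<\pi/2$,
\[
\langle G_\xi,G_\xi\rangle\sim C\,\Gamma_2(\ee+2x)\Gamma_2(\ee-2x)\,\xi^{2x^2+(1+\ee^2)/8}\,e^{4\xi-4\ee\sqrt\xi}\Big(1+\sum_{k\ge1}d_k\xi^{-k/2}\Big),
\]
where $C>0$ and the $d_k$ depend only on the central charge.
\end{thm}

\section{Open Problems}\label{s-open}
\subsection{The Constant and the Exponentially Small Terms}
To evaluate $C$ by our method one would have to solve \eqref{e-discrete} up to relative error $o(1)$ on the whole range $0<z\le1$. We have not done this. We also have not identified the error term in \eqref{e-forget}. The excited states of $\mathcal L$ give further formal solutions of \eqref{e-heat}, which should describe the dual partition function at other quantized values of the magnetic periods.

\subsection{Large Coulomb Parameters}
Our estimates are not uniform when $a$ has the same size as $\Lambda$. This range is needed for the large radius limit of Pestun's integral on the four-sphere \cite{Pes}. For imaginary $a$, \eqref{e-toda} does give the bound $|\Zi(a,\qq)|\le\Zi(0,|\qq|)$.

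\subsection{Other Gauge Theories}
Equation \eqref{e-heat} makes sense for every simply laced group, with the masses of the affine Toda theory in place of the $\omega_k$. We expect an analogue of Theorem \ref{t-main}, but Lemma \ref{l-stable} uses the ADHM construction. Theories with matter, and non-real $\ee_1/\ee_2$, are not treated here.

\appendix
\section{Estimates for the Propagator}\label{s-app}
We prove Proposition \ref{p-block}. Below, $c>0$ is a constant that may change from line to line.

\subsection{The Potential}
\begin{lem}\label{l-max}
For $|\phi|\le\pi/N$ we have $\Re(e^{\ii\phi}V)\le N\cos\phi$. Locally uniformly in $|\phi|<\pi/N$,
\[
\Re\big(e^{\ii\phi}V(\theta)\big)\le N\cos\phi-c\dist(\theta,2\pi P)^2 .
\]
\end{lem}
\begin{proof}
Let $|\phi|<\pi/N$. We maximize $\sum\cos x_i$ subject to $\sum x_i\equiv N\phi$ modulo $2\pi$. At a maximum all $\sin x_i$ are equal, and $\cos x_i+\cos x_j\ge0$ for $i\ne j$. If some $\cos x_i\le0$, then two of the cosines cancel, and the sum is at most $N-2<N\cos\phi$. Otherwise all $x_i$ equal $\phi+2\pi k/N$ for one $k$, and $k=0$ is the unique best choice. This maximum corresponds to $\theta\in2\pi P$ and is nondegenerate because $\cos\phi>0$. The claims follow by compactness and continuity.
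\end{proof}

For $\lambda>0$ and $0<z<1$ we have $M(z,\theta)=M(z,0)\prod_i\chi(\alpha_i(\theta))$, where $\chi(x)=(z;q)_\infty/(ze^{\ii x};q)_\infty$. This is the characteristic function of a sum $X$ of independent geometric random variables with parameters $zq^j$, $j\ge0$. Their variances are $\varsigma_j^2=zq^j/(1-zq^j)^2$, and
\begin{equation}\label{e-chi}
|\chi(x)|^{-2}=\prod_{j\ge0}\big(1+4\varsigma_j^2\sin^2(x/2)\big).
\end{equation}
Since $\varsigma_j^2\ge zq^j$ and $z/\lambda=\lambda\Lambda^2$, we get
\begin{equation}\label{e-Mbound}
|M(z,\theta)|\le M(z,0)\exp\big(-c\lambda\Lambda^2\dist(\theta,2\pi P)^2\big).
\end{equation}

\subsection{Localization}
Let $(b_r)$ be Brownian motion in $\h$ started at $\theta\in D$. The Feynman--Kac formula for a block $[t,t']$ reads
\[
(T_pu)(\theta)=\E\big[W\,u(b_{t'-t})\big],\qquad W=\exp\int_t^{t'}\Lambda(r)^2V(b_{t'-r})\,dr ,
\]
where $u$ is extended to $\h$ by the boundary condition. For $\lambda>0$, $W$ is instead the product of the factors $M_r(b_{t'-r})$ over the midpoints $r$ of the steps. Let $W_0$ be the value of $W$ on the constant path at the origin. Lemma \ref{l-max} and \eqref{e-Mbound} give
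\begin{equation}\label{e-W}
|W/W_0|\le\exp\Big(-c|\Lambda|^2\int_0^{t'-t}\dist(b_r,2\pi P)^2\,dr\Big),
\end{equation}
with the midpoint Riemann sum in place of the integral if $\lambda>0$. In particular $\|T_0\|\le|W_0|$, on any interval. For $\lambda=0$ we have $|W_0|=\exp\int N\Re\Lambda^2$.

By the Cauchy--Schwarz inequality, an operator of the form $u\mapsto\E[W'u(b_{t'-t})]$ has norm at most
\begin{equation}\label{e-CS}
\mathrm{const}\cdot\sup_\theta\big(\E|W'|^2\big)^{1/2}.
\end{equation}
This holds on $L^2(\h)$, and on $L^2(D)$ for $p$ in a compact set.

Let $T$ be the operator obtained by discarding the paths that leave $D$. It does not depend on $p$. Fix $r_0>0$ such that $D$ contains the ball of radius $3r_0$ about the origin. Consider a path that leaves $D$. Either it has diameter at least $r_0$, which has probability $O(e^{-c|\Lambda|/L})$, or it stays at distance at least $2r_0$ from $2\pi P$. In the second case $|W/W_0|\le e^{-cL|\Lambda|}$ by \eqref{e-W}. So \eqref{e-CS} gives
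\begin{equation}\label{e-kill}
\|T_p-T\|=O(e^{-c|\Lambda|/L})|W_0| .
\end{equation}
It remains to find $s$ and $v$ with $\|s^{-1}T-v\otimes v\|\le\delta/2$ and $|s|\ge|\Lambda|^{-C_1}|W_0|$. All claims of the proposition then follow from \eqref{e-kill}.

\subsection{The Gaussian Limit}
We regard $T$ as an operator on $L^2(\h)$ and rescale unitarily by $y=|\Lambda|^{1/2}\theta$. Time is then multiplied by $|\Lambda|$. The block has length $\ell\in[L,3L]$, and a step has length $\tau=\lambda\Lambda=\sqrt z\in[0,1]$.

Fix $L$. If the remaining claim failed, it would fail along a sequence of blocks with $|\Lambda|\to\infty$, and we could assume that $\varphi$, $\ell$ and $\tau$ converge. So it suffices to find the limit of a suitable multiple of $T$ along such a sequence, and to check that all limits are close to operators $v\otimes v$ when $L$ is large. We use the same letters for the limiting parameters. Along the sequence $\lambda\to0$, and the relative variation of $\Lambda$ inside a block tends to zero.

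Suppose first that $\tau<1$. From $\log M=\sum_{i}\sum_{r\ge1}z^re^{\ii r\alpha_i(\theta)}/r(1-q^r)$ and $\sum\alpha_i=0$ we obtain, for bounded $y$,
\[
\log\frac{M(z,\theta)}{M(z,0)}=-\frac{\sqrt z}{2(1-z)}\Big(\sum_i\alpha_i(y)^2+o(1)\Big).
\]
For $\lambda=0$ we have similarly $|\Lambda|^{-1}\Lambda^2(V-N)\to-\frac12e^{2\ii\varphi}\sum\alpha_i(y)^2$. Hence $W/W_0$ converges to the weight of a quadratic potential. The convergence is in mean square, uniformly for starting points $|y|\le R$, by bounded convergence. For $|y|>R$, both the weight of $T/W_0$ and the limiting weight are small in mean square when $R$ is large, by \eqref{e-W}. By \eqref{e-CS}, $T/W_0$ converges in norm.

In the eigenbasis of $\Omega$ the limit is a tensor product over $k$ of the one dimensional operators
\begin{align*}
&\exp\tfrac\ell2\big(\partial_y^2-e^{2\ii\varphi}\omega_k^2y^2\big)&&\text{if }\tau=0,\\
&\Big(e^{\tau\partial_y^2/4}\,e^{-\tau\omega_k^2y^2/2(1-\tau^2)}\,e^{\tau\partial_y^2/4}\Big)^{\ell/\tau}&&\text{if }0<\tau<1 .
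\end{align*}
By Mehler's formula, each of them has a kernel proportional to
\[
\exp\Big(-\frac{G_k}2\coth\vartheta_k\,(y^2+y'^2)+\frac{G_k\,yy'}{\sinh\vartheta_k}\Big).
\]
In the first case $G_k=e^{\ii\varphi}\omega_k$ and $\vartheta_k=\ell G_k$. In the second case
\[
G_k=\frac2\tau\tanh\frac{\vartheta'_k}2,\qquad\vartheta_k=\frac{\ell\,\vartheta'_k}\tau,\qquad\cosh\vartheta'_k=1+\frac{\tau^2\omega_k^2}{2(1-\tau^2)} .
\]
The $G_k$ stay in a compact subset of the right half plane, independent of $L$, and $\Re\vartheta_k\ge cL$. So the product of these kernels is within $O(e^{-cL})$ of $v\otimes v$ in Hilbert--Schmidt norm, where $v=\exp(-\frac12\sum G_ky_k^2)$. In these cases $s/W_0$ can be taken to be a nonzero constant along the sequence.

\subsection{The Last Steps}
Suppose now that $\tau=1$. The block consists of at most $3L+1$ steps, and in each of them $z\to1$ with $z\le q^{\kappa/N}$. The variance $\varsigma^2=\sum\varsigma_j^2$ of $X$ satisfies
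\[
\frac z{\lambda(1-z)}\le\varsigma^2\le\frac{\mathrm{const}}{\lambda^2}.
\]
By Chebyshev's inequality, $X$ lies with probability at least $1/2$ in a set of $O(\varsigma)$ integers. H\"older's inequality then gives
\[
\frac1{|D|}\int_D\frac{M(z,\theta)}{M(z,0)}\,d\theta=\sum_k\mathbb P(X=k)^N\ge c\,\varsigma^{1-N}.
\]
Let $x_i\in[-\pi,\pi]$ represent $\alpha_i(\theta)$. By \eqref{e-chi}, $|\chi(x_i)|\le(1+c\varsigma^2x_i^2)^{-1/2}$. On the set where $|x_l|$ is the largest of the $|x_i|$, it follows that
\[
\frac{|M(z,\theta)|}{M(z,0)}\le\prod_{i\ne l}(1+c\varsigma^2x_i^2)^{-N/(2N-2)} .
\]
The $x_i$ with $i\ne l$ are coordinates on the torus $\h/2\pi P$, and the exponent exceeds $1/2$ in modulus. So the integral of the left hand side over $D$ is $O(\varsigma^{1-N})$. The part with $|\theta|>R/\varsigma$ is a fraction of this bound that tends to zero as $R\to\infty$.

Consider the complex measures $M\,d\theta/\int_DM\,d\theta$ on $D$. They have mass one and bounded total variation. Since $\lambda\varsigma^2\to\infty$, their total variation concentrates at the origin in the variable $y\approx\theta/\sqrt\lambda$. The translates of the heat kernel depend continuously on the centre in $L^2(\h)$. Hence each step, with $M$ cut off outside $D$ and normalized in this way, converges in norm to a multiple of $v\otimes v$ with $v=e^{-y^2}$. The same then holds for the product of the steps.

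Relative to $W_0$, each normalization costs at most a fixed power of $\lambda\approx1/\Lambda$. So $|s|\ge|\Lambda|^{-C_1}|W_0|$, with $C_1$ depending only on $L$ and $N$. Cutting off $M$ instead of discarding paths changes the operator by $O(e^{-c|\Lambda|/L})|W_0|$, as in \eqref{e-kill}, which is negligible. This completes the proof of Proposition \ref{p-block}. \qed

\end{document}
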